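# Kwong's theorem for the fractional Laplacian and for mixed local–nonlocal operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $(-\Delta)^su+u=u^p$ has exactly one positive solution vanishing at infinity, up to translation, in every dimension, for every $s\in(0,1)$ and every subcritical $p$. No minimality or Morse index assumption is made. The same holds for $-\Delta+(-\Delta)^s$ and for every positive superposition of fractional Laplacians, and the solution is always nondegenerate. The proof is based on a shooting method for nonlocal equations.

## 1. Introduction

Let $n\ge1$, $p>1$ and $\lambda>0$. Let $\mu$ be a nonzero finite positive measure on $(0,1]$, and put $\bar s=\sup\operatorname{supp}\mu$. We study

$$\mathcal Au+\lambda u=u^p\quad\text{in }\mathbb R^n,\qquad \mathcal A=\int_{(0,1]}(-\Delta)^s\,d\mu(s).\tag{1}$$

The main examples are $\mathcal A=(-\Delta)^s$ and $\mathcal A=-\Delta+(-\Delta)^s$. The operator $(\mathcal A+\lambda)^{-1}$ is convolution with a positive integrable kernel. A *positive solution* of (1) is a positive continuous function that vanishes at infinity and satisfies $u=(\mathcal A+\lambda)^{-1}u^p$. For subcritical $p$, this includes every nonzero nonnegative weak solution of finite energy (Section 7).

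**Theorem 1.** *Equation (1) has a positive solution if and only if $(n-2\bar s)p<n+2\bar s$. In that case:*

1. *The positive solution $Q$ is unique up to translation. It is radial and strictly decreasing about its maximum point.*
2. *The operator $L=\mathcal A+\lambda-pQ^{p-1}$ on $L^2(\mathbb R^n)$ has Morse index one, and $\ker L=\operatorname{span}\{\partial_1Q,\dots,\partial_nQ\}$.*

### Previous results

For $\mathcal A=-\Delta$, uniqueness is the theorem of Kwong [K]; see also [C, M].

For $\mathcal A=(-\Delta)^s$, Frank–Lenzmann [FL] and Frank–Lenzmann–Silvestre [FLS] proved uniqueness and nondegeneracy of *ground states*, meaning positive solutions of Morse index one. Frank asked whether every positive solution is a ground state (see [JZZ, §1]). To our knowledge, this was known only for $n=1$, in the following cases:

- $s=1/2$ and $p=2$, by Amick–Toland [AT].
- $s>1/6$ and $p=2$, by Fall–Weth [FW1], who also proved nonradial nondegeneracy in all dimensions.
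- $s\ge1/3$ and $p\le\frac{1+s}{1-s}$ (with $p<3$ if $s=1/2$), and smaller ranges of $p$ for $1/5\le s<1/3$, by Jiang–Zeng–Zhou [JZZ].

For $\mathcal A=-\Delta+(-\Delta)^s$, Su–Zhang–Zhang [SZZ1] treated least energy solutions when $s$ is near $0$ or $1$. Dipierro–Su–Valdinoci–Zhang [DSVZ] posed the case of general $s$ as an open question, and the preprint [G] announces uniqueness and nondegeneracy for ground states. For $n=1$, [SZZ2] treats solutions of Morse index one for all $s$, and all positive solutions when $s\ge1/2$ and $\lambda\ge1$.

Theorem 1 settles both problems for all positive solutions, in all dimensions and for all admissible parameters. Its proof uses none of these uniqueness results.

Part 2 is the standing hypothesis of [DSVZ], so their Theorem 1.1 becomes unconditional.

**Corollary 2.** *Let $n\ge2$, $s\in(0,1)$, $p>1$ and $(n-2)p<n+2$, and let $\Omega$ be a smooth bounded domain. For small $\varepsilon>0$, the problem*
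$$-\varepsilon^2\Delta u+\varepsilon^{2s}(-\Delta)^su+u=u^p\ \text{ in }\Omega,\qquad u=0\ \text{ outside }\Omega,$$
*has a solution with $|u-Q((\cdot-\xi_\varepsilon)/\varepsilon)|\le C\varepsilon^{\gamma}$. Here $\gamma>0$, the points $\xi_\varepsilon$ stay in a compact subset of $\Omega$, and $Q$ is the radial positive solution for $\mathcal A=-\Delta+(-\Delta)^s$ and $\lambda=1$.*

### The method

There are three new ingredients.

First, we allow an unknown additive constant in the equation. For each height $M$ there is then exactly one decreasing "profile" $u_M$ with $u_M(0)=M$, and it depends continuously on $M$. Positive solutions correspond to zeros of $c(M)=u_M(\infty)$, so they all lie on one curve.

Second, the solution of least height has radial Morse index at most one. We prove this by following, along the curve, the linear equation satisfied by the *difference* of two profiles.

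Third, a profile of radial Morse index one with $c(M)\le0$ is radially nondegenerate. Here a monotonicity property of resolvents (Lemma 9) replaces scale invariance. It follows that $c$ decreases strictly after its first positive zero.

The plan is modelled on the ODE proofs [C, K, M]. Our energy identity is a resolvent form of the Hamiltonian of Cabré–Sire [CS] used in [FLS]; related one-dimensional identities appear in [SZZ2]. The nodal domain count follows [FL, FLS, KM], and the use of the sign of $w(0)\int w$ in Section 5 is inspired by [FW2].

## 2. The operator

Replacing $u$ by $\lambda^{-1/(p-1)}u$ and $\mu$ by $\mu/\lambda$, we assume $\lambda=1$. Set
$$\psi(z)=\int z^s\,d\mu(s),\qquad A=1+\psi,\qquad \beta(z)=\frac{zA'(z)}{A(z)}.$$

We use the following representation theorem [SSV, Theorem 6.2]. Suppose $\varphi\ge0$ on $(0,\infty)$ and $\varphi(0+)=0$. Suppose also that $\varphi$ extends holomorphically to $\mathbb C\setminus(-\infty,0]$, with $\operatorname{Im}\varphi\ge0$ in the upper half-plane. Then $\varphi$ is a complete Bernstein function: it is a nonnegative multiple of $z$ plus an integral of $tz/(1+tz)$ against a positive measure in $t\in(0,\infty)$.

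This applies to $\psi$ and to $1-1/A$. It also applies to $\beta$, because with $\tilde\mu=\mu+\delta_0$,
$$\operatorname{Im}\big(zA'\overline A\big)=\tfrac12\iint(s-s')|z|^{s+s'}\sin\big((s-s')\arg z\big)\,d\tilde\mu(s)\,d\tilde\mu(s')\ge0 .$$
Since $A(\infty)=\infty$ and $0<\beta<\bar s$ on $(0,\infty)$, we obtain

$$\frac1{A(z)}=\int\frac{dm(t)}{1+tz},\qquad \beta(z)=\int\frac{tz\,d\nu(t)}{1+tz},\qquad \psi(z)=\alpha z+\int\frac{tz\,d\omega(t)}{1+tz}.\tag{2}$$

Here $m$ is a probability measure and $\nu$ is finite and nonzero. If $\mu$ is concentrated at $1$, then $m$ is a point mass. Otherwise $\operatorname{Im}A(-x+i0)>0$ for all $x>0$, and so $\operatorname{supp}m=(0,\infty)$.

In any dimension $d$, put
$$R_t=(1-t\Delta)^{-1},\qquad G=A(-\Delta)^{-1}=\int R_t\,dm(t).$$
These operators are convolutions with positive, strictly radially decreasing kernels of mass one. For $s<\bar s$ and $t\le1$ we have $m((0,t])\le2/A(1/t)\le C_st^s$. By scaling of $R_t$, the kernel of $G$ therefore satisfies

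$$G\in L^\gamma(\mathbb R^d)\quad\text{if}\quad 0\le1-1/\gamma<\min\{1,2\bar s/d\}.\tag{3}$$

Iterating Young's inequality gives

$$q\in L^\infty,\quad \phi\in L^\gamma\ (1\le\gamma<\infty),\quad \phi=G(q\phi)\quad\Longrightarrow\quad\phi\in C_0(\mathbb R^d).\tag{4}$$

From now on $R_t,G$ act in $\mathbb R^n$, and $\tilde R_t,\tilde G$ denote the same operators in $\mathbb R^{n+2}$. Radial functions are regarded as functions of $r=|x|$. We use three spaces of radial functions:

- $\mathcal C=C([0,\infty])$, with the supremum norm.
- The Banach algebra $X$ of locally absolutely continuous $F\in\mathcal C$ with $\|F\|_X=\|F\|_\infty+\int_0^\infty|F'|\,dr<\infty$.
- $Y=X\cap W^{1,1}(\mathbb R^n)$, with the sum of the two norms.

For $\phi\in Y$ we have $r^{n-1}|\phi(r)|\le C\|\phi\|_Y$. Hence $\|F\phi\|_Y\le C\|F\|_X\|\phi\|_Y$.

**Lemma 3.**

(a) *$R_t$ and $G$ preserve nonincreasing functions and limits at infinity. They are contractions of $\mathcal C$, $X$ and $Y$. If $F\in\mathcal C$ is nonincreasing, then $GF\in X$.*

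(b) *Let $D=-r^{-1}\partial_r$. For $F\in X$, we have $DR_tF=\tilde R_tDF$ and $DGF=\tilde GDF$.*

(c) *Let $0\le F\in\mathcal C$. If $F=0$ on $[0,R]$, then $R_tF$ is nondecreasing on $[0,R]$. If $F=0$ on $[R,\infty)$, then $R_tF$ is nonincreasing on $[R,\infty)$.*

(d) *For $F\in X$ and $F_t=R_tF$,*

$$2\int_0^\infty F\,(GF)'\,dr=F(\infty)^2-\int\Big[F_t(0)^2+2t(n-1)\int_0^\infty\frac{(F_t')^2}{r}\,dr\Big]dm(t).\tag{5}$$

*Proof.* (a) A convolution of radially nonincreasing functions is radially nonincreasing. Limits at infinity are preserved by dominated convergence. For nonincreasing $F$, the function $R_tF$ is $C^1$ and
$$\int_0^\infty|(R_tF)'|\,dr=R_tF(0)-F(\infty)\le F(0)-F(\infty).$$
The rest follows from the Jordan decomposition, Young's inequality and Fubini's theorem. The last of these also gives $(GF)'=\int(R_tF)'\,dm$.

(b) On smooth radial functions, $D\Delta_{\mathbb R^n}=\Delta_{\mathbb R^{n+2}}D$. This proves the claim for constants and for radial $C_c^\infty$ functions, whose sums are dense in $X$. We pass to the limit using the continuity of $D:X\to\mathcal S'(\mathbb R^{n+2})$.

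(c) On an interval where $F=0$, the function $r^{n-1}(R_tF)'$ is nondecreasing. In the first case it vanishes at $0$. In the second case it cannot become positive, because $0\le R_tF\to0$ at infinity.

(d) Multiply $F=F_t-tF_t''-t\frac{n-1}rF_t'$ by $F_t'$. Integrate in $r$, using $F_t'(0)=F_t'(\infty)=0$, and then integrate in $t$. ∎

## 3. Rigidity for monotone potentials

Call $q$ *admissible* if $q\in X$, $q\ge0$ and $q$ is nonincreasing. We consider the equation

$$\zeta=G(q\zeta)+k,\qquad k\in\mathbb R.\tag{6}$$

**Lemma 4.** *Let $q$ be admissible with $q(\infty)<1$, and let $\zeta\in\mathcal C$ solve (6). Then $\zeta\in X$. If $k=0$, then $\zeta\in Y\cap H^\kappa(\mathbb R^n)$ for some $\kappa>1/2$.*

*Proof.* Write $q=q_1+q_2$ with $q_2=\min\{q,q(R)\}$. Write $G=G_1+G_2$ with $G_2=\int_{t\le\delta}R_t\,dm$. Then
$$\zeta=G_1(q_1\zeta)+k+T\zeta,\qquad T=Gq_2+G_2q_1.$$
As $R\to\infty$, $q_2\to q(\infty)$ in $X$. So if $R$ is large and $\delta$ is then chosen small, $T$ has norm less than one on each of $\mathcal C$, $X$ and $Y$.

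The function $q_1\zeta$ is bounded with compact support, and the kernel of $G_1$ lies in $W^{1,1}$. Hence $G_1(q_1\zeta)$ is a radial function in $W^{1,1}\cap W^{1,\infty}$, and so belongs to $Y$. The Neumann series gives $\zeta\in X$, and $\zeta\in Y$ if $k=0$.

In the latter case $q\zeta\in W^{1,1}\cap L^\infty\subset H^\tau$ for all $\tau<1/2$. Since $G$ gains a positive number of derivatives, the last claim follows. ∎

The next result replaces uniqueness for the initial value problem. It is essential that $k$ is not assumed to vanish.

**Proposition 5.** *Let $q$ be admissible with $q(\infty)\le1$, and let $\zeta\in X$ solve (6). If $\zeta(0)=0$, then $\zeta\equiv0$ and $k=0$.*

*Proof.* Put $F=q\zeta+k$ and $\ell=\zeta(\infty)$. Then $\zeta=GF$, $F(\infty)=\ell$ and $k=(1-q(\infty))\ell$. Since $\zeta(0)=0$,
$$2\int_0^\infty F\zeta'\,dr=q(\infty)\ell^2+\int_0^\infty|q'|\zeta^2\,dr+2k\ell .$$
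Thus (5) becomes
$$(1-q(\infty))\ell^2+\int_0^\infty|q'|\zeta^2\,dr+\int\Big[F_t(0)^2+2t(n-1)\int_0^\infty\frac{(F_t')^2}r\,dr\Big]dm=0 .$$
Every term is nonnegative, so every term vanishes. In particular $k=0$.

If $n\ge2$, then $F_t\equiv0$ for $m$-almost every $t$, and so $\zeta\equiv0$.

If $n=1$ and $m$ has full support, then $F_t(0)=t^{-1/2}\int_0^\infty e^{-r/\sqrt t}F(r)\,dr$ vanishes for all $t$. Hence $F\equiv0$.

If $n=1$ and $m=\delta_t$, then $-t\zeta''+\zeta=q\zeta$ with $\zeta(0)=\zeta'(0)=0$. Hence $\zeta\equiv0$. ∎

Let $\mathcal E(\phi)=\int A(|\xi|^2)|\hat\phi|^2\,d\xi$, with form domain $\mathcal H\subset L^2$. For admissible $q$ define
$$\Lambda_j(q)=\sup_{E\subset\mathcal H_{\rm rad},\ \dim E=j}\ \ \inf_{0\ne\phi\in E}\frac{\int q\phi^2}{\mathcal E(\phi)} .$$
These are the max–min values of $G^{1/2}qG^{1/2}$ on $L^2_{\rm rad}$, which is a compact perturbation of $q(\infty)G$. They have the following properties.

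- Each $\Lambda_j$ is continuous in $q$ for the supremum norm.
- Those $\Lambda_j$ that exceed $q(\infty)$ are exactly the eigenvalues $\Lambda>q(\infty)$ of $G(qw)=\Lambda w$ in $L^2_{\rm rad}$.
- These eigenvalues are simple, and their eigenfunctions lie in $Y$ and do not vanish at $0$. This follows from (4), Lemma 4 and Proposition 5, applied to $q/\Lambda$.
- If $\Lambda_1>q(\infty)$, its eigenfunction can be taken positive, because $\mathcal E(|\phi|)\le\mathcal E(\phi)$ and $G>0$. By orthogonality, no other of these eigenfunctions is positive.

## 4. The shooting curve

Put
$$g(u)=u_+^p,\qquad f(u)=g(u)-u,\qquad u_*=p^{-1/(p-1)}\in(0,1).$$
The convex function $f$ decreases strictly on $(-\infty,u_*]$ and increases strictly on $[u_*,\infty)$.

A *profile* is a nonincreasing $u\in\mathcal C$ such that
$$c:=u(\infty)\le u_*,\qquad u=Gg(u)-f(c).$$
Formally, $\mathcal Au=f(u)-f(c)$. Profiles belong to $X$ by Lemma 3(a).

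If $u,\bar u$ are profiles with limits $c,\bar c$, then $\zeta=u-\bar u$ solves (6) with

$$q=\int_0^1g'\big(\theta u+(1-\theta)\bar u\big)\,d\theta,\qquad k=f(\bar c)-f(c).\tag{7}$$

This $q$ is admissible, because $g'$ is nondecreasing and locally absolutely continuous and its argument is a nonincreasing element of $X$. Moreover $q(\infty)\le g'(u_*)=1$.

**Proposition 6.** *For each $M\in\mathbb R$ there is exactly one profile $u_M$ with $u_M(0)=M$. The map $M\mapsto u_M$ is continuous into $\mathcal C$, and $u_M\equiv M$ for $M\le u_*$.*

*Proof.* Uniqueness follows from (7) and Proposition 5. Constants $M\le u_*$ are profiles. For the rest we need a Liouville property:

$$0\le v\in\mathcal C,\quad v\ge\gamma Gv,\quad\gamma>1\quad\Longrightarrow\quad v\equiv0.\tag{8}$$

Indeed, otherwise $v>0$, and Schur's test gives $\|G\|_{L^2\to L^2}\le1/\gamma$. But this norm equals $1/A(0)=1$.

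For $0\le\varepsilon\le1$, define an $\varepsilon$-profile in the same way as a profile, but with the equation

$$u=G\big(g(u)+\varepsilon e^{-r^2}\big)-f(c).\tag{9}$$

*Step 1: $\varepsilon$-profiles of any height $M$ exist when $\varepsilon>0$.* Consider the closed convex set of continuous nonincreasing $u$ with $u(0)=M$ and $u\ge M-g(M)-1$, in the topology of locally uniform convergence. With $F=g(u)+\varepsilon e^{-r^2}$, the map
$$u\longmapsto M+GF-GF(0)$$
sends this set continuously into itself. Its range is equicontinuous because $G\in L^1$. The Schauder–Tychonoff theorem gives a fixed point. Letting $r\to\infty$ identifies the additive constant, so (9) holds.

Now $v=u-c$ is positive, and $v\ge g'(c)Gv$ by convexity. By (8), $c\le u_*$.

*Step 2: an energy inequality.* Let $u$ be an $\varepsilon$-profile of height $M$, with $\varepsilon\ge0$. Apply (5) to $F=g(u)+\varepsilon e^{-r^2}-f(c)$. By Jensen's inequality $\int F_t(0)^2dm\ge M^2$, so $2\int_0^\infty Fu'\,dr\le c^2-M^2$. Since $u'\le0$, this gives

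$$\int_c^M\big(f(\tau)-f(c)+\varepsilon\big)\,d\tau\ge0.\tag{10}$$

*Step 3: compactness.* Let $u_j$ be $\varepsilon_j$-profiles with $\varepsilon_j\to0$ and $u_j(0)\to M$. The oscillation of $u_j$ is at most $g(u_j(0))+1$, and the $u_j$ are equicontinuous. Along a subsequence, $u_j(\infty)\to c\le u_*$ and $u_j\to u$ locally uniformly. Then $u=Gg(u)-f(c)$, and $c'=u(\infty)$ satisfies $c'\ge c$ and $f(c')=f(c)$.

Suppose $c'>c$. Then $c'>u_*$ and $u-c'\ge g'(c')G(u-c')$. By (8), $u\equiv c'=M$. But then $f<f(c)$ on $(c,M)$, which contradicts the limit of (10).

So $c'=c$, and $u$ is a profile of height $M$. The convergence is uniform, since the $u_j$ are monotone and converge pointwise on $[0,\infty]$ to a continuous function.

Steps 1 and 3 prove existence. Step 3 with $\varepsilon_j=0$, together with uniqueness, proves continuity. ∎

We write $c(M)=u_M(\infty)$. We write $q_{M,N}$ for the potential (7) of the pair $u_M,u_N$. It depends continuously on $(M,N)$ in $\mathcal C$.

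## 5. The second radial eigenfunction

**Proposition 7.** *Let $q$ be admissible, with $q(\infty)=0$ and $\Lambda_2(q)=1$. Let $w=G(qw)$ be a radial eigenfunction with $w(0)>0$. Then*
$$\int_{\mathbb R^n}w=\int_{\mathbb R^n}qw\le0 .$$
*Moreover, there is $r_0>0$ with $q(r_0)>0$ such that $w\ge0$ on $[0,r_0]$ and $w\le0$ on $[r_0,\infty)$.*

*Proof.* By simplicity, $\Lambda_1>1>\Lambda_3$. In particular the form $\mathcal F(\phi)=\mathcal E(\phi)-\int q\phi^2$ has the following property:

$$\text{there is no three-dimensional subspace of }\mathcal H_{\rm rad}\text{ on which }\mathcal F\le0.\tag{11}$$

*Step 1: the sign of the integral.* The operator $K=Gq$ is compact on $\mathcal C$. By Lemma 4, its positive eigenvalues are the $\Lambda_j$, and their eigenspaces are one-dimensional. For $\theta\in(1/\Lambda_1,1)$ put
$$h(\theta)=\big((1-\theta K)^{-1}1\big)(0).$$
This continuous function has no zeros, by Lemma 4 and Proposition 5 with $k=1$.

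For $j=1,2$, let $\phi_j$ be an eigenfunction for $\Lambda_j$. The decomposition
$$\mathcal C=\mathbb R\phi_j\oplus\Big\{\zeta:\int q\phi_j\zeta=0\Big\}$$
is $K$-invariant, and $\Lambda_j-K$ is invertible on the second summand. Therefore, as $\theta\to1/\Lambda_j$,
$$h(\theta)=\frac{\alpha_j}{1-\theta\Lambda_j}+O(1),\qquad \alpha_j=\frac{\phi_j(0)\int q\phi_j}{\int q\phi_j^2}.$$
Since $\alpha_1>0$, we have $h<0$ on the whole interval. Letting $\theta\uparrow1$ gives $\alpha_2\le0$, that is, $\int qw\le0$. Also $\int w=\int qw$, because $G$ has mass one.

*Step 2: $w$ changes sign at most twice.* We use Krein's theorem on strings ([KM, Theorem 3.1 and Appendix A], [SSV, Chapter 15]). Since $\psi$ is a complete Bernstein function with $\psi(0)=0$, there is a locally finite measure $\mathfrak a$ on $[0,\infty)$ such that, for $z>0$,
$$\psi(z)=\min\Big\{\int_0^\infty|\varphi'|^2dy+z\int_{[0,\infty)}|\varphi|^2d\mathfrak a:\ \varphi(0)=1\Big\}.$$
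The minimizer $\varphi_z$ takes values in $[0,1]$.

Consider functions $U(x,y)$ that are locally absolutely continuous in $y\ge0$ with values in $L^2(\mathbb R^n)$. The Fourier transform in $x$ gives
$$\tilde{\mathcal F}(U):=\iint|\partial_yU|^2dx\,dy+\iint|\nabla_xU|^2dx\,d\mathfrak a(y)+\int(1-q)U(\cdot,0)^2dx\ \ge\ \mathcal F(U(\cdot,0)).$$
Equality holds for the function $W$ defined by $\hat W(\xi,y)=\varphi_{|\xi|^2}(y)\hat w(\xi)$. Consequently $\tilde{\mathcal F}(W,U)=\mathcal F(w,U(\cdot,0))=0$ for every $U$ of finite energy.

By Lemma 4, $y\mapsto W(\cdot,y)$ is continuous into $H^\kappa_{\rm rad}$ with $\kappa>1/2$. So $W$ is continuous on $\{r>0,\ y\ge0\}$. Let $O$ be a component of $\{W\ne0\}$ in this set. On each horizontal or vertical line on which $W$ is locally absolutely continuous, so is $W1_O$, and its derivative is $1_O$ times that of $W$. Hence $W1_O$ has finite energy, different components give $\tilde{\mathcal F}$-orthogonal functions, and
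$$\tilde{\mathcal F}(W1_O)=\tilde{\mathcal F}(W,W1_O)=0.$$
So $\mathcal F\le0$ on the span of their traces. By (11), at most two components meet $\{y=0\}$.

Suppose $w$ had alternating signs at four radii. Then the first and third radii, and the second and fourth, would be joined by disjoint paths in a half-plane. This is impossible.

By Step 1, $w$ takes negative values. Put $r_0=\inf\{w<0\}$ and $r_1=\sup\{w<0\}\le\infty$. We have shown that $w=w_1-w_2+w_3$, where the $w_i\ge0$ are supported in $[0,r_0]$, $[r_0,r_1]$ and $[r_1,\infty)$ respectively. Both $w_1$ and $w_2$ are nonzero.

*Step 3: $w_3=0$.* Suppose not. Each $w_i$ lies in $\mathcal H$, since it is $w_+$ or $w_-$ times a bounded Lipschitz function. By (2), for $i\ne j$,
$$\mathcal F(w_i,w_j)=-J_{ij},\qquad J_{ij}=\int\langle w_i,R_tw_j\rangle\,d\omega(t)\ge0 .$$
Using $\mathcal F(w,w_i)=0$, we get
$$\mathcal F(a_1w_1-a_2w_2+a_3w_3)=J_{13}(a_1-a_3)^2-J_{12}(a_1-a_2)^2-J_{23}(a_2-a_3)^2 .$$
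Let $I_i=\int_{\mathbb R^n} w_i$. Lemma 3(c), applied to $w_1$ and to $w_3$, gives
$$J_{12}/I_2\ge J_{13}/I_3,\qquad J_{23}/I_2\ge J_{13}/I_1.$$
Step 1 gives $I_2\ge I_1+I_3$. Therefore, for all real $x,y$,
$$J_{12}x^2+J_{23}y^2\ge J_{13}(I_1+I_3)\Big(\frac{x^2}{I_3}+\frac{y^2}{I_1}\Big)\ge J_{13}(x+y)^2 .$$
So $\mathcal F\le0$ on the span of the $w_i$, which contradicts (11).

Finally, $\int qw\le0$ forces $qw<0$ somewhere beyond $r_0$. Hence $q(r_0)>0$. ∎

## 6. Nondegeneracy at Morse index one

Throughout this section, $u$ is a profile with $u(0)>0$ and $u(\infty)=-a\le0$. Put
$$v=u+a,\qquad\rho=g(u),\qquad q=g'(u),\qquad v_t=R_t\rho .$$
Then $v=G\rho=\int v_t\,dm$ and $q(\infty)=0$.

**Proposition 8.** *We have $\Lambda_1(q)>1$ and $\Lambda_2(q)\ne1$.*

The proof occupies the rest of the section. The function $v$ is the difference of the profiles $u$ and $-a$, so $v\in Y$ by (7) and Lemma 4. By monotonicity,
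$$\int_0^\infty|v'|r^n\,dr=n\int_0^\infty vr^{n-1}dr<\infty.$$
Thus $v$, $\rho$, $x\cdot\nabla v$ and $x\cdot\nabla\rho=q\,x\cdot\nabla v$ are integrable on $\mathbb R^n$. Applying $-n-\xi\cdot\nabla_\xi$ to $\hat v=\hat\rho/A(|\xi|^2)$ gives the dilation identity

$$x\cdot\nabla v=G\big(q\,x\cdot\nabla v+2\beta(-\Delta)\rho\big),\qquad \beta(-\Delta)\rho=\int t(-\Delta v_t)\,d\nu(t).\tag{12}$$

The last integral converges in $L^1$, since $t(-\Delta v_t)=\rho-v_t$.

We now work in $\mathbb R^{n+2}$. The functions $V=Dv$ and $V_t=Dv_t$ are nonnegative and integrable there. By Lemma 3(b),
$$V=\tilde G(qV),\qquad V_t=\tilde R_t(qV).$$
They are therefore positive, and they lie in $C_0$ by (4). In particular, $q$ is strictly decreasing on $S=\{q>0\}$, which is an open ball or the whole space.

We use the following Perron–Frobenius principle in $\mathbb R^{n+2}$.

**(PF)** *If $\phi\ge0$, $\int qV\phi<\infty$ and $\phi\le\tilde G(q\phi)$ a.e. on $S$, then $\phi/V$ is a.e. constant on $S$.*

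To prove it, integrate the inequality against $qV$. This shows that equality holds a.e. on $S$. Subtract a multiple of $V$ from $\phi$ to get $\phi_1$ with $\int qV\phi_1=0$. If $\phi_1$ is not zero on $S$, it changes sign there, so $|\phi_1|<\tilde G(q|\phi_1|)$ a.e. on $S$. Integrating against $qV$ gives a contradiction.

**Lemma 9.** *Let $P(r)=\int_0^r\rho(\tau)\tau^{n-1}d\tau$. For every $t>0$, the positive function*
$$\sigma_t(r)=\frac{-r^{n-1}v_t'(r)}{P(r)}$$
*is nonincreasing on $(0,\infty)$ and strictly decreasing on $S$.*

*Proof.* Write $\phi^*(r)=\sup_{\tau\ge r}\phi(\tau)$ for the least nonincreasing majorant of $\phi$.

The function $\tilde G(qV^*)$ is nonincreasing and dominates $V$, so it dominates $V^*$. By (PF), $V$ is nonincreasing on $S$. Hence $qV$, $V_t$ and $V$ are nonincreasing everywhere. Being integrable on $\mathbb R^{n+2}$, they are $O(r^{-n-2})$.

Let $b=r^{-n}P$. This function is positive and bounded, and it is at least a constant times $r^{-n}$ for large $r$. So $\sigma_t=V_t/b$ and $\sigma:=V/b=\int\sigma_t\,dm$ lie in $C_0$. Differentiating $rb'+nb=\rho$ gives
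$$-\Delta_{\mathbb R^{n+2}}b=qV=q\sigma b.$$
It follows that for bounded continuous radial $H$, the function $\Sigma=\tilde R_t(bH)/b$ solves

$$-t\,b^{-2}\operatorname{div}(b^2\nabla\Sigma)+(1+tq\sigma)\Sigma=H\quad\text{in }\mathbb R^{n+2}.\tag{13}$$

This holds classically, since radial functions with continuous Laplacian are $C^2$. The choice $H=q\sigma$ gives $\Sigma=\sigma_t$.

*Claim: if $H$ is nonincreasing and $H\ge q\sigma$, then $\Sigma\ge\sigma_t^*$.*

Certainly $\Sigma\ge\sigma_t$. Fix $r$, and choose $r_1\ge r$ with $k:=\sigma_t(r_1)=\sigma_t^*(r)>0$. We may assume $r_1>r$. Then $r_1$ is a local maximum of $\sigma_t$, and the equation for $\sigma_t$ gives
$$k\le(1-tk)\,(q\sigma)(r_1).$$
Thus $tk<1$, and $k\le(1-tk)H$ on $[0,r_1]$. On this interval we therefore have
$$(1+tq\sigma)k\le k+tkH\le H.$$
So the constant $k$ is a subsolution of (13) in the ball of radius $r_1$, and $\Sigma(r_1)\ge k$. The maximum principle gives $\Sigma(r)\ge k$. This proves the claim.

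Apply the claim with $H=q\sigma^*$ and integrate in $t$:
$$\tilde G(qb\sigma^*)\ge b\int\sigma_t^*\,dm\ge b\sigma^* .$$
By (PF), $\sigma^*/\sigma$ is constant on $S$. Hence $q\sigma$ is nonincreasing, and it is strictly decreasing on $S$.

We may now apply the claim with $H=q\sigma$. It gives $\sigma_t\ge\sigma_t^*$, so $\sigma_t$ is nonincreasing. If $\sigma_t$ were equal to a constant $k$ on an interval in $S$, then (13) would give $k=(1-tk)q\sigma$ there. This is impossible, because $k>0$ and $q\sigma$ is strictly decreasing. ∎

*Proof of Proposition 8.* We have the pointwise identity

$$qv=p\rho+aq.\tag{14}$$

So $\int qv^2\ge p\int\rho v=p\,\mathcal E(v)$, and $\Lambda_1(q)\ge p>1$.

Suppose $\Lambda_2(q)=1$, and take $w$ and $r_0$ from Proposition 7. Brackets denote integration over $\mathbb R^n$. Since $\langle qw,v\rangle=\langle G(qw),\rho\rangle=\langle w,\rho\rangle$, identity (14) gives

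$$(p-1)\langle w,\rho\rangle=-a\int qw\ge0.\tag{15}$$

Pairing (12) with $qw$ gives

$$\int t\,\langle w,-\Delta v_t\rangle\,d\nu(t)=0.\tag{16}$$

We will show that the integrand in (16) is positive.

First, $w$ is nonincreasing on $[0,r_0]$. To see this, write $w=G(qw_+)-G(qw_-)$. By Lemma 3(c), $G(qw_-)$ is nondecreasing on $[0,r_0]$. Put $\phi=(Dw)_-1_{\{r<r_0\}}\in L^1(\mathbb R^{n+2})$. Then
$$D(qw_+)=1_{\{r<r_0\}}(qDw+wDq)\ge-q\phi .$$
By Lemma 3(b), $Dw\ge-\tilde G(q\phi)$ for a.e. $r<r_0$. Hence $\phi\le\tilde G(q\phi)$. Since $\phi$ vanishes on the nonempty open set $S\cap\{r>r_0\}$, (PF) gives $\phi=0$.

Now fix $t$. Put $k=\sigma_t(r_0)>0$ and $\Psi=P\,(\sigma_t-k)$, so that
$$\Psi'=r^{n-1}(-\Delta v_t-k\rho).$$
By Lemma 9, $\Psi>0$ on $(0,r_0)$, and $\Psi$ vanishes at both endpoints. Since $w(0)>0=w(r_0)$,
$$\int_0^{r_0}w\Psi'\,dr=-\int_0^{r_0}w'\Psi\,dr>0 .$$
On $(r_0,\infty)$ we have $w\le0$ and $\Psi'=P'(\sigma_t-k)+P\sigma_t'\le0$. Adding the two contributions and using (15),
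$$\langle w,-\Delta v_t\rangle>k\langle w,\rho\rangle\ge0 .$$
This contradicts (16). ∎

## 7. Proof of Theorem 1

### Symmetry

We use moving planes in integral form, as in [CLO]. Let $u$ be a positive solution. Let $x^\ell$ be the reflection of $x$ in the hyperplane $\{x_1=\ell\}$, and put $d_\ell(x)=u(x)-u(x^\ell)$ on $\{x_1>\ell\}$. Then

$$d_\ell(x)=\int_{y_1>\ell}\big[G(x-y)-G(x^\ell-y)\big]\big(u(y)^p-u(y^\ell)^p\big)\,dy,\tag{17}$$

and the bracket is positive. Hence
$$\|(d_\ell)_+\|_\infty\le\big\|G\big(pu^{p-1}1_{\{d_\ell>0\}}\big)\big\|_\infty\,\|(d_\ell)_+\|_\infty .$$
Choose $R$ with $pu^{p-1}\le1/2$ outside $B_R$. Since $G\in L^1$, there is $\delta>0$ such that $|\{d_\ell>0\}\cap B_R|<\delta$ implies $d_\ell\le0$. This condition holds for $\ell\ge R$.

Let $\ell_0$ be minimal such that $d_\ell\le0$ for all $\ell\ge\ell_0$. It is finite because $u$ is positive and vanishes at infinity. If $d_{\ell_0}\not\equiv0$, then $d_{\ell_0}<0$ by (17). The measure condition then holds for $\ell$ near $\ell_0$, contradicting minimality. So $u$ is symmetric about $\{x_1=\ell_0\}$.

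There is no second parallel plane of symmetry, so $d_\ell<0$ for $\ell>\ell_0$. Thus $u$ decreases strictly in $x_1>\ell_0$. The same holds in every direction, so $u$ is radial and strictly decreasing about its maximum point.

Up to translation, the positive solutions are therefore exactly the profiles $u_M$ with $M>0$ and $c(M)=0$.

### Uniqueness

Assume that a positive solution exists. The function $c$ is continuous, and $c(M)=M$ on $[0,u_*]$. So $c$ has a least positive zero $M_1$, and $c>0$ on $(0,M_1)$. Put $Q=u_{M_1}$.

*Step 1: $\Lambda_2(q_{M_1,M_1})\le1$.* For $0\le N\le M_1$ we have
$$q_{M_1,N}(\infty)=c(N)^{p-1}\le1/p<1.$$
For $N=0$ the potential is $Q^{p-1}$, and $Q$ is a positive eigenfunction with eigenvalue $1$. Hence $\Lambda_2(q_{M_1,0})<1$.

Suppose $\Lambda_2(q_{M_1,N})=1$ for some $N\in(0,M_1)$, and let $w$ be an eigenfunction. Then $w(0)\ne0$. By (7), the function
$$\zeta=Q-u_N-\frac{M_1-N}{w(0)}\,w$$
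solves (6) with $k=f(c(N))$, and $\zeta(0)=0$. But $k\ne0$, because $0<c(N)<1$. This contradicts Proposition 5.

By continuity, $\Lambda_2(q_{M_1,N})<1$ for all $N\in[0,M_1)$. Letting $N\uparrow M_1$ completes Step 1.

*Step 2: $c$ is strictly decreasing on $[M_1,\infty)$.* Call $M\ge M_1$ *good* if $c(M)\le0$ and $\Lambda_2(q_{M,M})\le1$. The good points form a closed set, which contains $M_1$ by Step 1. At a good point, Proposition 8 gives

$$\Lambda_1(q_{M,M})>1>\Lambda_2(q_{M,M}).\tag{18}$$

For $M',M''$ near $M$, the same inequalities hold for $q_{M',M''}$, and $q_{M',M''}(\infty)<1$. So $1$ is not an eigenvalue for this potential. If $c(M')=c(M'')$, then (7) and Lemma 4 force $u_{M'}=u_{M''}$. Thus $c$ is injective near every good point.

Let $M_2$ be the supremum of those $M$ for which all of $[M_1,M]$ is good, and suppose $M_2<\infty$. Then $c$ is continuous and locally injective on an open interval containing $[M_1,M_2]$, so it is strictly monotone there. It is decreasing, since $c>0$ to the left of $M_1$. Together with (18) at $M_2$, this shows that all points slightly to the right of $M_2$ are good. This is a contradiction.

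So $M_2=\infty$, and the same reasoning shows that $c$ is strictly decreasing on $[M_1,\infty)$. Therefore $M_1$ is the only positive zero of $c$. This proves part 1.

### The linearized operator

Let $q=pQ^{p-1}$. The Morse index of $L$ is the number of eigenvalues $\Lambda>1$ of $Gq$ on $L^2(\mathbb R^n)$, and $\ker L$ is the eigenspace for $\Lambda=1$. By (18) at $M_1$, the radial functions contribute exactly one eigenvalue greater than $1$ and none equal to $1$.

The nonradial part is standard (compare [FLS, FW1]). The functions $\partial_iQ=-x_iV$ lie in $L^2$ and in $\ker L$. Suppose that
$$G(q\phi)=\Lambda\phi,\qquad\Lambda\ge1,\qquad\int q\phi\,\partial_iQ=0\ \text{ for all }i.$$
The orthogonality is automatic if $\Lambda>1$. If $\Lambda=1$, it can be arranged by subtracting a combination of the $\partial_iQ$. It suffices to show that $\phi$ is radial.

Fix a unit vector $e$, and let $\phi_e$ be the odd part of $\phi$ under reflection in $e^\perp$. On odd functions, $G$ acts on the half-space $\{x\cdot e>0\}$ through a positive symmetric kernel $G_e$, as in (17). On this half-space, $h=-\partial_eQ$ is positive, $h=G_e(qh)$, and $\int qh\phi_e=0$.

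If $\phi_e\ne0$, it therefore changes sign in the half-space, and so $|\phi_e|<G_e(q|\phi_e|)$. Integrating against $qh$ gives a contradiction. Hence $\phi_e=0$ for every $e$, and $\phi$ is radial. This proves part 2.

### The range of existence

Let $Q$ be a positive solution. Pair (12) with $Q^p$ and use $\int Q^{p+1}=\mathcal E(Q)$. This gives
$$\frac{n(p-1)}{p+1}\,\mathcal E(Q)=2\int\beta(|\xi|^2)A(|\xi|^2)|\hat Q|^2\,d\xi<2\bar s\,\mathcal E(Q).$$
So $(n-2\bar s)p<n+2\bar s$.

Conversely, assume this inequality. Equivalently, $\theta_0:=\frac{p-1}{p+1}<\min\{1,2\bar s/n\}$. By (3), $G$ maps $L^{1+1/p}$ boundedly into $L^\gamma$ for all $\gamma$ near $p+1$.

We maximize $\langle\rho,G\rho\rangle$ on the unit ball of $L^{1+1/p}$. By Riesz's rearrangement inequality, there is a maximizing sequence of nonnegative radially nonincreasing functions $\rho_j$, and we may assume $\rho_j\rightharpoonup\rho$. The functions $G\rho_j$ are nonincreasing and satisfy
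$$G\rho_j\le C\min\{r^{-n/\gamma_1},r^{-n/\gamma_2}\}\qquad\text{for some }\gamma_1<p+1<\gamma_2 .$$
By Helly's theorem and dominated convergence, a subsequence converges to $G\rho$ in $L^{p+1}$. So $\rho$ is a maximizer. By its Euler–Lagrange equation, a positive multiple $u$ of $G\rho$ satisfies $u=G(u^p)$.

Finally, let $u\in L^{p+1}$ be any nonzero nonnegative solution of $u=G(u^p)$. This covers weak solutions in $\mathcal H$, because $\mathcal H\subset L^{p+1}$. Fix $\theta\in(\theta_0,\min\{1,2\bar s/n\})$, and suppose $u\in L^\gamma$ with $\gamma\ge p+1$. By (3) and Young's inequality, either $u\in L^\infty$, or $u\in L^{\gamma'}$ with
$$\frac1{\gamma'}=\frac p\gamma-\theta\le\frac1\gamma-(\theta-\theta_0).$$
After finitely many steps, $u$ is bounded. It is then positive and uniformly continuous, and it vanishes at infinity because it lies in $L^{p+1}$. So $u$ is a positive solution, and Theorem 1 is proved. ∎
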